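# Non-equilibrium fluctuations of non-gradient exclusion processes in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Kawasaki dynamics with positive local rates, reversible for the Bernoulli measures, started from a product measure with an arbitrary smooth profile. We prove that the density fluctuations converge to the linearized equation of fluctuating hydrodynamics. The result holds in every dimension and on every bounded time interval, with no gradient condition, attractiveness or smallness assumption.

## 1. Introduction

For a nearest-neighbour bond $b=\{x,y\}$, let $\eta^b$ be the configuration $\eta\in\{0,1\}^{\mathbb T_N^d}$ with $\eta_x,\eta_y$ exchanged. Put
$$\pi_bf(\eta)=f(\eta^b)-f(\eta),\qquad L=\sum_b c_b\pi_b .$$
As in [F24], the rates $c_b$ are strictly positive and covariant under the shifts $\tau_x$. They depend only on the set $\hat b$ of sites within distance $r_0$ of $b$, and not on $\eta_x,\eta_y$.

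Let $\langle\cdot\rangle_a$ denote expectation under the Bernoulli measure $\nu_a$, and let $\chi(a)=a(1-a)$. For a local $\mathbb R^d$-valued function $F$, set
$$\Xi_i=(\eta_0-\eta_{e_i})e_i+\sum_y\pi_{0,e_i}\tau_yF,\qquad \Gamma_F=\sum_i c_{0,e_i}\,\Xi_i\otimes\Xi_i .$$
The diffusion matrix is defined by $2\chi(a)\,\xi\cdot D(a)\xi=\inf_F\xi\cdot\langle\Gamma_F\rangle_a\xi$. It is symmetric, uniformly elliptic and smooth on $[0,1]$ [B, F24].

Fix $\rho_0\in C^\infty(\mathbb T^d;(0,1))$ and $T<\infty$. Let $\rho$ solve $\partial_t\rho=\nabla\cdot(D(\rho)\nabla\rho)$ with initial value $\rho_0$. Let $U_{s,t}\phi$ be the solution at time $s\le t$ of
$$\partial_s\phi_s+D(\rho(s,\cdot)):\nabla^2\phi_s=0,\qquad \phi_t=\phi .$$
Start the process from the product measure with means $\rho_0(x/N)$, and set
$$Y^N_t(\phi)=N^{-d/2}\sum_x\phi(x/N)\big(\eta_x(N^2t)-\mathbb E\,\eta_x(N^2t)\big).$$

**Theorem.** *Let $d\ge1$.*

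1. *$\sup_N\sup_{t\le T}\mathbb E\,Y^N_t(\phi)^2\le C\|\phi\|_{C^6}^2$.*
2. *The finite-dimensional distributions and the covariances of $Y^N$ converge to those of the centred Gaussian process with*
$$\mathbb E\,Y_s(\phi)Y_t(\psi)=\int\chi(\rho_0)\,U_{0,s}\phi\;U_{0,t}\psi+\int_0^{s\wedge t}\!\!\int2\chi(\rho)\,\nabla U_{u,s}\phi\cdot D(\rho)\nabla U_{u,t}\psi\;du .$$
*Convergence in law also holds in $L^2([0,T];H^{-k})$ for $k>6+d/2$.*

Equivalently, with $\dot W$ a space-time white noise, the limit solves
$$\partial_tY=\sum_{i,j}\partial_i\partial_j\big(D_{ij}(\rho)Y\big)+\nabla\cdot\big(\sqrt{2\chi(\rho)D(\rho)}\,\dot W\big).$$

**Previous results.** The hydrodynamic limit for this model was proved by Funaki, Uchiyama and Yau [FUY], following Varadhan [V]. It was made quantitative, with a small exponent, in [F24, FGW]. Non-gradient fluctuation theorems were known in equilibrium [Lu, F96, GZ].

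Out of equilibrium, the classical results use duality (for example [R]) or treat one-dimensional gradient systems [CY]. Jara and Menezes [JM] treated perturbations of simple exclusion for $d\le3$. The best general result is due to Landim and Sethuraman [LS], for gradient rates and $d\le3$. They name the non-gradient case and the case $d\ge4$ as open problems. The theorem treats both. To my knowledge it is new for non-gradient rates even when $d=1$, and for general gradient rates when $d\ge4$.

Unlike [LS], I take product initial laws and centre at the exact mean. In high dimension one cannot centre at $\rho$, even for simple exclusion, because the lattice error has order $N^{d/2-2}$. I do not prove an expansion of the mean or tightness in the Skorokhod topology.

**Method.** The proof has three parts and needs no sharp entropy bound.

- In Sections 3–4 we show that local marginals of the true law are dominated by equilibrium, up to errors smaller than any power of $N$. This combines local entropy estimates in the spirit of [Fr, JLQY] with an iteration over scales in the spirit of [AL].
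- In Section 5 we solve the equilibrium Kolmogorov equation to any polynomial accuracy, in a norm to which that domination applies. We iterate a two-scale expansion related to the one in [GY].
- In Section 6 these two results yield a closed inequality for the variance.

## 2. Notation and inputs

Time is now microscopic, $0\le t\le TN^2$, and $N$ is large. We write $\mu_t$ for the law of $\eta(t)$, $\rho_t(x)=\rho(t/N^2,x/N)$, and $\nu^t$ for the product measure with means $\rho_t$. Reference densities $a$ stay in a fixed compact subset of $(0,1)$. Constants $C$ in exponents depend only on $d$ and the rates, unless stated otherwise.

Let $B_n(x)$ be the $\ell^\infty$-ball and $B_n=B_n(0)$. On lattice functions, $\nabla_i$ and $\nabla_i^-$ are forward and backward differences. With $w_i=c_{0,e_i}(\eta_0-\eta_{e_i})$ we have $L\sum\phi(x)\eta_x=\sum\nabla\phi(x)\cdot\tau_xw$.

For a *flux* $J=(J_b)$, put $\operatorname{div}J=\sum_b\pi_bJ_b$. We use the following elementary facts.

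- If $f$ is odd under the exchange $b$, then $f=\pi_b(-f/2)$.
- If a permutation $\sigma$ is a product of exchanges $b_i$, then $f\circ\sigma-f=\sum_i\pi_{b_i}f_i$, where each $f_i$ is $f$ composed with a permutation.
- In $L^2(\nu_a)$, $\|\pi_{x,y}f\|^2\le4|\gamma|\sum_{b\in\gamma}\|\pi_bf\|^2$ for a path $\gamma$ from $x$ to $y$.

We use two results from the literature.

**(I1)** ([FGW]; stated in [F24, Corollary 5.3 and Proposition 5.4].) There is $\alpha>0$ such that for each $k$ there is $F$, with support radius $r(F)\le k$ and $\|F\|_\infty\le Ck^3$, satisfying
$$\sup_a|\langle\Gamma_F\rangle_a-2\chi(a)D(a)|\le Ck^{-\alpha}.$$
Moreover, let $\Lambda=B_l$, let $\bar\eta$ be the density in $\Lambda$, and let
$$\mathcal G_i=\sum_{x,x+e_i\in\Lambda}\tau_xw_i+\sum_{x\in B_{l-r(F)-1}}\tau_xLF_i+\sum_jD_{ij}(\bar\eta)\sum_{x,x+e_j\in\Lambda}(\eta_{x+e_j}-\eta_x).$$
With $L^\Lambda=\sum_{b\subset\Lambda}c_b\pi_b$, under every canonical measure on $\Lambda$ and for every exterior configuration,
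$$\langle\mathcal G_i(-L^\Lambda)^{-1}\mathcal G_i\rangle\le C|\Lambda|\,(k^{-\alpha}+l^{-\alpha}+k^C/l).$$

**(I2)** ([Y97].) The logarithmic Sobolev constant of simple exclusion in a cube of side $l$ is at most $Cl^2$, uniformly in the particle number.

Put $P(a)=\int_0^aD$.

**Lemma 2.1.** *There is $\gamma>0$ such that, for large $n$, there are $F_i$, $G_{ij}$ and $E_{i,b}$ ($b\subset B_n$), supported in $B_n$ and bounded by $n^C$, with*
$$w_i+LF_i=\sum_j(1-\tau_{e_j})G_{ij}+\operatorname{div}E_i,\tag{2.1}$$
$$|\langle\Gamma_F\rangle_a-2\chi D(a)|+|\langle G\rangle_a-P(a)|+\Big(n^d\sum_b\langle E_{i,b}^2\rangle_a\Big)^{1/2}\le n^{-\gamma}\quad(0\le a\le1).\tag{2.2}$$
*There is also a version frozen at a given $a$. In it, (2.1) holds, the bound on $E$ holds at that $a$, and $G_{ij}=D_{ij}(a)\eta_0+\operatorname{div}E'_{ij}$, with $E'$ supported in $B_n$ and bounded by $n^C$.*

*Proof.* Use (I1) with $l=\lfloor n/2\rfloor$ and $k$ a small power of $l$. Then $|\Lambda|^{-1}\mathcal G_i$ is the divergence of $(2|\Lambda|)^{-1}c_b\pi_b(-L^\Lambda)^{-1}\mathcal G_i$. This flux obeys the bound on $E$ in (2.2). It is bounded by $n^C$, because
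$$\|e^{tL^\Lambda}\mathcal G_i\|_\infty\le\min(1,2^{|\Lambda|}e^{-ct/l^2})\|\mathcal G_i\|_\infty .$$

Replacing the first two sums in $|\Lambda|^{-1}\mathcal G_i$ by exact averages costs a flux $O(k^Cl^{-d-1})$ per bond. These averages differ from $w_i+LF_i$ by terms $(1-\tau_{e_j})g$. Here $g$ is a combination of translates of $w_i$ and $LF_i$, hence a divergence.

The remaining sum telescopes along lines $[y,z]$, $z=y+2le_j$, into terms $-|\Lambda|^{-1}D_{ij}(\bar\eta)(\eta_y-\eta_z)$. Let $g_{ij}=P_{ij}\big((2l)^{-1}\sum_{0\le s<2l}\eta_{se_j}\big)$. Then
$$(1-\tau_{e_j})\tau_yg_{ij}=(2l)^{-1}\tilde D\,(\eta_y-\eta_z),$$
where $\tilde D$ does not depend on $\eta_y,\eta_z$. Both $\tilde D$ and $D_{ij}(\bar\eta)$ are within $Cl^{-1/2}$ of $D_{ij}(a)$ in $L^2(\nu_a)$.

Include the average of $\tau_yg_{ij}$ over the lines in $G_{ij}$. The error on each line is odd under the exchange of $y,z$ and has norm $O(l^{-d-1/2})$. It is therefore the divergence of a flux of that size along the line. This proves (2.1) and (2.2). For the frozen version, replace $P(u)$ by $D(a)u$. ∎

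Let $\mathcal A=\sum D_{ij}(a)\nabla_j^-\nabla_i$, and let $p_t$ be the kernel of $e^{t\mathcal A}$. The symbol of $-\mathcal A$ is real and comparable to $|\xi|^2$. Shifting the Fourier contour gives
$$|\nabla^jp_t(x)|\le C_j(1+t)^{-(d+j)/2}e^{-|x|/\sqrt{1+t}}.\tag{2.3}$$

## 3. Entropy estimates for conditioned laws

Let $q\le e^h\mu_t$ be a probability measure. By approximation we may assume it is positive. Put $g_s=e^{(t-s)L}(dq/d\mu_t)$ and $q_s=g_s\mu_s$, so that $q_s\le e^h\mu_s$. With $\alpha_b=g_s(\eta^b)/g_s(\eta)$ and $\mathsf l(\alpha)=\alpha\log\alpha-\alpha+1$, differentiation gives
$$\frac d{ds}q_s(f)=\sum_bq_s(c_b\alpha_b\pi_bf),\qquad H(q_0|\mu_0)+\int_0^t\mathsf k=H(q|\mu_t)\le h,\tag{3.1}$$
where $\mathsf k(s)=\sum_bq_s(c_b\mathsf l(\alpha_b))$. We shall use Young's inequality
$$\alpha y\le\vartheta\,\mathsf l(\alpha)+\vartheta(e^{y/\vartheta}-1),\qquad\vartheta>0.\tag{3.2}$$

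Fix $a$ and a set $X$. Let $X_k$ be the $r_1k$-neighbourhood of $X$, where $r_1=2r_0+2$. Let $f_k$ and $H_k$ be the density and the entropy of $q|_{X_k}$ relative to $\nu_a$. With $\varpi_k=(1-e^{-1/R})e^{-k/R}$ and norms in $L^2(\nu_a)$, set
$$\mathcal H_R(q)=\sum_{k\ge0}\varpi_kH_k,\qquad\mathcal D_R(q)=\sum_{k\ge0}\varpi_k\sum_{\hat b\subset X_k}\|\pi_b\sqrt{f_k}\|^2 .$$

**Lemma 3.1.** *For $\epsilon>0$ and $R\ge R_\epsilon$, uniformly in $X$,*
$$\frac d{ds}\mathcal H_R(q_s)+c_\epsilon\mathcal D_R(q_s)\le C_\epsilon R^{-2}\mathcal H_R(q_s)+(1+2\epsilon)\mathsf k(s).$$

*Proof.* We have $H_k'=\sum_bq_s(c_b\alpha_b\pi_b\log f_k)$.

If $\hat b\subset X_k$, use (3.2) with $\vartheta=1+\epsilon$ and pair $\eta$ with $\eta^b$. The exponential term becomes
$$-\tfrac\vartheta2\big\langle c_b\,\pi_b(f_k^{1/\vartheta})\,\pi_b(f_k^{1-1/\vartheta})\big\rangle_a\le-c_\epsilon\|\pi_b\sqrt{f_k}\|^2 .\tag{3.3}$$

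For each $b$ there is at most one $k$ such that $b$ meets $X_k$ but $\hat b\not\subset X_k$, and then $\hat b\subset X_{k+1}$. For this $k$, put $y=\pi_b\log f_k$ and apply (3.2) to $\varpi_ky$ with $\vartheta=\epsilon$. Let $\sigma=\varpi_k/\epsilon\le\frac12$. Let $\tilde f$ be the density on $X_k\cup\hat b$, so $\tilde f\le Cf_k$. Pair $\eta$ with $\eta^b$, labelled so that $y\ge0$. Then
$$\begin{aligned}\tilde f(e^{\sigma y}-1)+\tilde f^b(e^{-\sigma y}-1)&=\tilde f(e^{\sigma y}+e^{-\sigma y}-2)+(\tilde f-\tilde f^b)(1-e^{-\sigma y})\\&\le C\sigma^2(\pi_b\sqrt{f_k})^2+C\sigma\,|\pi_b\tilde f^{1/2}|\,|\pi_b\sqrt{f_k}| .\end{aligned}$$

Put $\delta_b=\|\tilde f^{1/2}-f_k^{1/2}\|$ and $\mathsf e_b=\|\pi_b\sqrt{f_{k+1}}\|$. By convexity of the Dirichlet form, the exponential term of this bond is at most $C_\epsilon\varpi_k(\mathsf e_b^2+\mathsf e_b\delta_b+\delta_b^2/R)$. The negative terms (3.3) of the same bond, summed over indices above $k$, have size at least $c_\epsilon R\varpi_k\mathsf e_b^2$. Half of them absorbs everything except $C_\epsilon\varpi_k\delta_b^2/R$.

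Now $\delta_b^2$ is at most the conditional relative entropy of $\eta|_{\hat b}$ given $\eta|_{X_k}$. Such entropies are superadditive over disjoint sets, because $\nu_a$ is a product measure. Hence $\sum_b\delta_b^2\le C(H_{k+1}-H_k)$. Summation by parts in $k$ finishes the proof. ∎

The proof applies, with $\mathsf k=0$ and any initial law, to the finite-volume generator $L_Y=\sum_{\hat b\subset Y}c_b\pi_b$. Apply it to densities $1+zu$, let $z\to0$, and take adjoints. If $\Pi_Z$ is conditional expectation given $\eta|_Z$, we obtain, for $f$ supported in $X$,
$$\|(1-\Pi_{X_k})e^{tL_Y}f\|\le Ce^{-k/2R}\|f\|\qquad(t\le R^2).\tag{3.4}$$

The next lemma applies the relative entropy method [Y91, F24] to conditioned laws.

**Lemma 3.2.** *There is $\kappa\in(0,\frac12)$ such that $H(q|\nu^t)\le N^{d-\kappa}$ whenever $q\le\exp(N^{d/2})\mu_t$. This is uniform over initial profiles bounded in $C^6$ and bounded away from $0$ and $1$.*

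*Proof.* Let $f_s=dq_s/d\nu_{1/2}$. Inequality (3.3) on the whole torus gives $\int\sum_b\|\pi_b\sqrt{f_s}\|^2ds\le CN^d$. Also
$$|q_s(\pi_bJ)|\le\|\pi_b\sqrt{f_s}\|\;q_s\big(2J(\eta)^2+2J(\eta^b)^2\big)^{1/2}.\tag{3.5}$$

Let $\bar\eta_x$ be the density in $B_k(x)$. If $g$ has range $Cn\le k$ and is bounded by $n^C$, its average over permutations of $B_k$ is $\langle g\rangle_{\bar\eta_0}+O(n^C/k)$. So (3.5) gives
$$\int\sum_x|q_s(\tau_xg-\langle g\rangle_{\bar\eta_x})|\,ds\le N^{d+2}(n^C/k+k^C/N).\tag{3.6}$$
Take $k$ a small power of $N$, and $n$ a small power of $k$.

Let $\varphi=\log(\rho/(1-\rho))$, with $\varphi_s$ its lattice version, and put
$$S_s=\sum_x\Big[\varphi_s(x)\eta_x-\log\frac{1+e^{\varphi_s(x)}}2+\nabla\varphi_s(x)\cdot\tau_xF\Big].$$
Then $H(q_s|\nu^s)=q_s(\log f_s-S_s)+O(n^CN^{d-1})$. By (3.2) with $\vartheta=1$ and the change of variables $\eta\mapsto\eta^b$,
$$\frac d{ds}q_s(\log f_s-S_s)\le\mathsf k+q_s\Big(\sum_bc_b(e^{\pi_bS}-1)-\partial_sS\Big).$$
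By Taylor's formula and (2.1), the last integrand equals, up to $O(n^CN^{d-3})$,
$$\sum_x\nabla\varphi_s\cdot\tau_x\operatorname{div}E+N^{-2}\sum_x\Big[\partial^2\varphi:\tau_xG+\tfrac12\partial\varphi\cdot(\tau_x\Gamma_F)\partial\varphi-\dot\varphi\,(\eta_x-\rho)\Big].$$
Here $\partial$ and the dot denote macroscopic derivatives.

The first sum contributes $O(N^{d-c})$ after time integration. This follows from (3.5), Cauchy–Schwarz, (3.6) applied to $n^d\sum_b(E_b(\eta)^2+E_b(\eta^b)^2)$, and (2.2).

With the same error, (3.6) and (2.2) replace the bracket by $\sigma(\bar\eta_x)$, where
$$\sigma(u)=\partial^2\varphi:P(u)+\chi(u)\,\partial\varphi\cdot D(u)\partial\varphi-\dot\varphi\,(u-\rho).$$
Now $\sigma(\rho)=\partial\cdot(P(\rho)\partial\varphi)$ has integral zero, and $\sigma'(\rho)=0$ is the hydrodynamic equation. By the entropy and Hoeffding inequalities,
$$q_s\Big(\sum_x(\bar\eta_x-\rho_s(x))^2\Big)\le CH(q_s|\nu^s)+CN^{d-c}.$$
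Gronwall's inequality concludes the proof. ∎

Conditioning on a deviation and using the entropy inequality, we deduce that for every $\psi$,
$$\mu_t\Big(\Big|\sum_x\psi(x)(\eta_x-\rho_t(x))\Big|>CN^{(d-\kappa)/2}\|\psi\|_{\ell^2}\Big)\le2e^{-N^{d/2}}.\tag{3.7}$$

## 4. Local domination by equilibrium

**Proposition 4.1.** *Fix $0<\beta\le\kappa/(d+2)$ and $m,A,\epsilon>0$. Let $X$ be a union of $m$ cubes of side $\ell=\lfloor N^{\beta/4d}\rfloor$, and suppose $|\rho_t-a|\le N^{-\beta}$ on $X$. For large $N$, every event $\mathsf A$ depending on $\eta|_X$ satisfies*
$$\mu_t(\mathsf A)\le N^\epsilon\nu_a(\mathsf A)+N^{-A}.$$
*This is uniform in $t,X,a$, and in the initial profile as in Lemma 3.2.*

*Proof.* Constants may depend on $m$. Fix $t_*$ with $|\rho_{t_*}-a|\le2N^{-\beta}$ on $X$, and define
$$\mathsf H(R,h)=\sup\{\mathcal H_R(q):q\le e^h\mu_t,\ (t_*-R^2)_+\le t\le t_*\}.$$
We claim that for each large $K$ there are $\delta_K,C_K>0$ with the following property. Suppose
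$$\ell\le R\le N^{1-\beta}/K,\qquad d\log N\le h\le R^{d/2},\qquad\Theta:=\mathsf H(KR,2h)+h\le\delta_KR^d .$$
Then, with $C$ independent of $K$,
$$\mathsf H(R,h)\le CK^{-d}\Theta+C_Kh+CN^{-2\beta}R^d.\tag{4.1}$$

**Step 1: block densities.** Let $B$ be a cube of side $\lceil R/K^d\rceil$ within distance $CKR$ of $X$, and let $\bar\eta_B$ be its density. Let $t\in[t_*-2R^2,t_*]$, $t\ge0$, and $q\le e^{2h}\mu_t$. We show that
$$|q(\bar\eta_B)-a|\le\mathsf d:=C\sqrt{\Theta/(KR)^d}+C_K\sqrt{h/R^d}+CN^{-\beta}.\tag{4.2}$$

Put $s_0=(t-K^2R^2/2)_+$ and $W(x)=\exp(-\operatorname{dist}(x,X)/r_1KR)$. Let $n$ be a constant to be chosen. Let $f^x_s$ and $H_s^x$ be the density and entropy of $q_s$ on $B_n(x)$. Superadditivity and Lemma 3.1 give, on $[s_0,t]$ and for each $b\subset B_n$,
$$\sum_xW|q_s(\eta_x)-a|^2\le C\Theta,\qquad\sum_xWH^x_s\le C_n\Theta,\qquad\int_{s_0}^t\sum_xW\|\pi_{b+x}\sqrt{f_s^x}\|^2\le C\Theta.\tag{4.3}$$

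Let $\phi_s=p_{t-s+\epsilon_0R^2}*1_B/|B|$. Choose $\epsilon_0=\epsilon_0(K)$ so small that $\sum(\phi_t-1_B/|B|)^2/W\le(KR)^{-d}$. By (4.3), it suffices to prove (4.2) with $\sum\phi_t\eta$ in place of $\bar\eta_B$. By (2.3),
$$|\nabla^j\phi_s|\le C_KR^{-d-j}e^{-\operatorname{dist}(\cdot,B)/KR}.$$

Use the frozen version of Lemma 2.1, with $F$ centred, and put
$$v_s=\sum_x\phi_s(x)(\eta_x-a)+\sum_x\nabla\phi_s(x)\cdot\tau_xF .$$
Then
$$(\partial_s+L)v_s=\sum_x\big[\nabla\phi_s\cdot\tau_x\operatorname{div}E+\nabla^-\nabla\phi_s:\tau_x\operatorname{div}E'+\partial_s\nabla\phi_s\cdot\tau_xF\big].$$
We have $|q_s(\tau_xF)|\le C_n\sqrt{H_s^x}$ and
$$|q_s(\tau_x\pi_bE_b)|\le2\|\pi_{b+x}\sqrt{f^x_s}\|\big(\|E_b\|+C_n\sqrt{H^x_s}\big),$$
and likewise for $E'$. By Cauchy–Schwarz and (4.3), the integrated drift and the two endpoint values of the $F$-term are together at most
$$\big[C_Kn^{-\gamma}+C_{K,n}(\sqrt{\delta_K}+R^{-1})\big]\sqrt{\Theta/R^d}.$$
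Choose $n$ large and then $\delta_K$ small, so that the bracket is at most $K^{-d/2}$.

By (3.1), there remains the term $\int\sum_bq_s(c_b(\alpha_b-1)\pi_bv_s)$. We have $\|\pi_bv_s\|_\infty\le C_KR^{-d-1}$ and $\int\sum_b\|\pi_bv_s\|_\infty^2\le C_KR^{-d}$. So (3.2) with $\vartheta=(hR^d)^{-1/2}$ bounds this term by $C_K\sqrt{h/R^d}$.

Finally consider $q_{s_0}(\sum\phi_{s_0}(\eta-a))$. If $s_0>0$, then $\sum\phi_{s_0}^2/W\le C(KR)^{-d}$, and (4.3) applies. If $s_0=0$, the bound $H(q_0|\mu_0)\le2h$ gives $CN^{-\beta}+C_K\sqrt{h/R^d}$. This proves (4.2).

Applying (4.2) to $\mu_t$ conditioned on a deviation of either sign gives
$$\mu_t(|\bar\eta_B-a|>\mathsf d)\le2e^{-2h}.\tag{4.4}$$

**Step 2: proof of (4.1).** Let $q\le e^h\mu_t$ with $t_*-R^2\le t\le t_*$. If $t\le R^2$, use Lemma 3.1 from time zero, together with $\mathcal H_R(q_0)\le2h+CN^{-2\beta}R^d$.

Otherwise Lemma 3.1 gives $s\in[t-R^2,t]$ with $\mathcal D_{KR}(q_s)\le C\Theta/R^2$. For $k\le KR$, cover $X_k$ by disjoint cubes $B$ as in Step 1, of total volume at most $C(k+R)^d$. Split the entropy on their union by conditioning on the particle numbers. Use (I2), tensorized, for the conditional part, and the standard lower bound on binomial probabilities for the numbers. This gives
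$$H_k\le C(R/K^d)^2\mathcal D_{KR}(q_s)+C\sum_B\big(|B|\,q_s((\bar\eta_B-a)^2)+\log N\big).$$
By (4.4), this is at most $CK^{-2d}\Theta+C(k+R)^d\mathsf d^2+C_K\log N$.

The indices $k>KR$ contribute at most $CKe^{-K}\mathcal H_{KR}(q_s)$ to $\mathcal H_R(q_s)$. Thus $\mathcal H_R(q_s)$ satisfies the bound (4.1). Lemma 3.1 on $[s,t]$ transfers it to $q$.

**Step 3: iteration.** Assume $A\ge d$. Let $\ell\le R\le\ell^2$, $h=A\log N$ and $x_j=\mathsf H(K^jR,2^jh)/(K^jR)^d$. At the last $j$ with $K^jR\le N^{1-\beta}$, Lemma 3.2 and the entropy inequality give $x_j\le C_KN^{-2\beta}$. By (4.1),
$$x_j\le Cx_{j+1}+C_K(2K^{-d})^jhR^{-d}+CN^{-2\beta}.$$
For $K$ large, the product of all the factors $C$ is at most $N^{\beta/2}$. Downward induction gives $x_j\le N^{-\beta}+C_K(2K^{-d})^jhR^{-d}$. It also verifies the smallness hypothesis of (4.1) at each step. Hence, for the time $t$ of the proposition,
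$$\mathcal H_R(q)\le C_{m,A}\log N\qquad(\ell\le R\le\ell^2,\ q\le N^A\mu_s,\ |s-t|\le\ell^3).\tag{4.5}$$

**Step 4: the sharp constant.** Suppose $\mu_t(\mathsf A)=e^{-h}\ge N^{-A}$, and put $q=\mu_t(\cdot\,|\mathsf A)$. Then $\log(1/\nu_a(\mathsf A))\le H_0\le\mathcal H_R(q)$ for every $R$.

Assume first that $t\ge\ell^3$. By (4.5) and Lemma 3.1, $\int_{t-\ell^3}^t\mathcal D_{\ell^2}(q_s)\,ds\le C\log N$. Since $\int_{\ell^2}^{\ell^3}du/u\ge c\log N$, there is $s$ with
$$\ell^2\le t-s\le\ell^3,\qquad(t-s)\mathcal D_{\ell^2}(q_s)\le C .$$

Take a new large constant $K$, and put $R=K\sqrt{t-s}$. For $k\le KR$, cover $X_k$ by at most $C_m$ disjoint cubes $B$ of side $\lceil K^2R\rceil$. The set $X_k$ fills a fraction at most $CK^{-d}$ of each cube. Let $\nu^{\rm can}$ be the product of the canonical measures on these cubes, with the observed particle numbers. The conditional entropy inequality and (I2) give
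$$\tfrac12H_k\le CK^6+q_s\big(\log\nu^{\rm can}(\sqrt{f_k})\big).$$

By Stirling's formula, the marginal of a canonical measure on at most half of $B$ is bounded by $C\nu_{\bar\eta_B}$. Cauchy–Schwarz in $L^2(\nu_a)$ therefore gives
$$\log\nu^{\rm can}(\sqrt{f_k})\le C+CK^{-d}\sum_B|B|(\bar\eta_B-a)^2 .$$
By (4.5) and the entropy inequality, the last sum has $q_s$-mean at most $C\log N$. The indices $k>KR$ are handled as in Step 2. Thus $\mathcal H_R(q_s)\le\epsilon\log N$ if $K$, and then $N$, are large. Lemma 3.1 yields
$$\log(1/\nu_a(\mathsf A))\le e^{C_\epsilon/K^2}\big(\epsilon\log N+(1+2\epsilon)h\big).$$

If $t<\ell^3$, take $s=0$ and $R=K\ell^{3/2}$. Then $\mathcal H_R(q_0)\le H(q_0|\mu_0)+o(1)$, and (3.1) gives the same bound. Since $h\le A\log N$ and $\epsilon$ is arbitrary, the proposition follows. ∎

Call $f$ *$(m,\ell)$-local* if it is supported in a union of $m$ cubes of side $\ell$. The cubes may be far apart. Define
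$$\|f\|_{m,\ell}=\inf\sum_\alpha\big(\|f_\alpha\|_{L^2(\nu_a)}+N^{-m}\|f_\alpha\|_\infty\big),$$
where the infimum is over decompositions $f=\sum f_\alpha$ into $(m,\ell)$-local functions. By taking conditional expectations, the pieces can be chosen inside the support of $f$. Proposition 4.1 gives
$$\|f\|_{L^2(\mu_t)}\le N^\epsilon\|f\|_{m,\ell}\tag{4.6}$$
whenever $\ell\le N^{\beta/4d}$ and $|\rho_t-a|\le\frac12N^{-\beta}$ on the support of $f$.

## 5. Solving the equilibrium equation to any order

In this section we work on $\mathbb Z^d$, with $\|\cdot\|$ the norm of $L^2(\nu_a)$. Put
$$\omega_x=(\eta_x-a)/\sqrt{\chi(a)},\qquad\mathcal E(f)=\sum_b\|\pi_bf\|^2,\qquad\|J\|^2=\sum_b\|J_b\|^2 .$$
"Negligible" means smaller than every power of $N$, relative to the data.

An *$(m,\ell)$-divergence* is a function $\operatorname{div}J$ whose bonds and supports all lie in one union of $m$ cubes of side $\ell$.

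An *$R$-bump* is a function $\psi$ with $\|\psi\|_{\ell^1}\le1$ and $\|\nabla^j\psi\|_\infty\le R^{-d-j}$ for $j\le d+7$. An *$R$-monomial* of degree $k$ is
$$\ell^{kd}\sum_{x_1,\dots,x_k\text{ distinct}}\ \prod_i\psi_i(x_i)\omega_{x_i},$$
where the $\psi_i$ are $R$-bumps.

**Proposition 5.1.** *Let $\ell=N^\varsigma$ with $0<\varsigma<\frac14$. Fix $m$, $A$ and $0<\zeta<\varsigma$. There is $m'$ with the following property. Write $\|\cdot\|_*=\|\cdot\|_{m',N^\zeta\ell}$ and $[t]=1+t/\ell^2$.*

*Let $f$ be $(m,\ell)$-local with $\|f\|+N^{-m}\|f\|_\infty\le1$. Put $\iota=1$ if $f$ is an $(m,\ell)$-divergence, and $\iota=0$ otherwise. Then there is a piecewise smooth $u_t$, $0\le t\le N^2$, with $u_0=f$, such that:*

*(a) the total $\|\cdot\|_*$-mass of $(\partial_t-L)u$, jumps included, is at most $N^{-A}$;*

*(b) with $\mathsf g(t)=\sum_b\|\pi_bu_t\|_*$,*
$$\|u_t\|_*\le N^\zeta[t]^{-\iota/2},\qquad\|\mathsf g\|_{L^2(t,t+\ell^2)}\le N^\zeta\ell^{d/2}[t]^{-(1+\iota)/2};$$

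*(c) for each $R\ge\ell^2$ there is a combination $S_t$ of $R$-monomials of degree at most $m'$, with total coefficient mass at most $N^\zeta[t]^{-\iota/2}$, such that*
$$\|u_t-S_t\|_*\le N^\zeta(R/\ell)[t]^{-(1+\iota)/2}.$$

*All these functions are supported within distance $N^\zeta(\ell+\sqrt t)$ of the support of $f$.*

The idea is to evolve $f$ exactly for a short time, and then by a corrected free evolution. The error is a sum of local functions with smaller total norm, to which we apply the construction again.

### 5.1 Local evolution

Suppose $y_0$, $J$ and $g$ live in a union $X$ of cubes of side $\lambda$. Let $Y$ be the $\lambda\log^2N$-neighbourhood of $X$. The *local evolution* solves $\partial_ty=L_Yy+\operatorname{div}J+g$ for time at most $\lambda^2$. By (3.4), $(L-L_Y)y$ is negligible. The energy inequality gives
$$\sup_t\|y_t\|+\Big(\int\mathcal E(y_t)\Big)^{1/2}\le C\Big(\|y_0\|+\Big(\int\|J\|^2\Big)^{1/2}+\int\|g\|\Big).\tag{5.1}$$
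Sup norms grow at most polynomially in $N$, and $y_t-y_0-\int_0^tg$ is a divergence in $Y$. Inequality (5.1) also holds for $L$ itself.

### 5.2 A two-scale identity

For a kernel $\Psi$ on $(\mathbb Z^d)^k$, put
$$I(\Psi)=(k!)^{-1/2}\sum_{\mathbf x}\Psi(\mathbf x)\,\omega_{\mathbf x},$$
where $\omega_{\mathbf x}=\prod\omega_{x_i}$ for distinct coordinates and $\omega_{\mathbf x}=0$ otherwise. Then $\|I(\Psi)\|\le\|\Psi\|$, the $\ell^2$ norm. Equality holds for symmetric kernels vanishing on the diagonals.

We also need a version that respects conservation exactly. Define $I^\sharp$ in the same way, except at tuples with repetitions. There, take $\omega_{\mathbf x}$ to be a product over $k$ distinct sites, obtained by moving each coordinate by at most $k$. Choose these sites symmetrically in $\mathbf x$.

Let $\Psi$ be symmetric. Use the frozen version of Lemma 2.1 at range $n$, with $F$ centred. Let $g^Z$ denote $g$ with the sites of $Z$ integrated out. Set
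$$g_{x,i}=\sqrt{k/\chi(a)}\;I(\nabla_{1,i}\Psi(x,\cdot)),\qquad\bar g_x=g_x^{B_{2n}(x)},\qquad\tilde I(\Psi)=I(\Psi)+\sum_x\bar g_x\cdot\tau_xF .$$
Here $\nabla_{1,i}$ acts on the first variable. On kernels, $\mathcal A$ denotes the sum of the operators $\mathcal A$ in each variable. Let $\Delta$ be the set of tuples with two coordinates within distance $3n$.

**Lemma 5.2.** *We have $L\tilde I(\Psi)=I(\mathcal A\Psi)+\operatorname{div}J+\mathcal C$, where*
$$\|J\|\le Ck^Cn^{-\gamma}\|\nabla\Psi\|+(kn)^C\big(\|\nabla^2\Psi\|+\|1_\Delta\nabla\Psi\|\big),\tag{5.2}$$
$$\|\mathcal C\|\le Ck^C\|1_\Delta\nabla^2\Psi\|,\qquad\|(\tilde I-I)(\Psi)\|+\mathcal E(\tilde I(\Psi))^{1/2}\le(kn)^C\|\nabla\Psi\|.\tag{5.3}$$
*Also $L\tilde I(\Psi)=I^\sharp(\mathcal A\Psi)+\operatorname{div}J^\sharp$, where $J^\sharp$ satisfies (5.2) up to a factor $C_k$.*

*Proof.* Suppose $h_x$ has degree at most $k$ and does not involve $B_n(x)$. Every monomial of $h_x\tau_xF$ then meets $B_n(x)$ and has degree at most $k+|B_n|$. So a given monomial occurs for at most $(kn)^C$ values of $x$, and
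$$\Big\|\sum_xh_x\tau_xF\Big\|^2\le(kn)^C\sum_x\|h_x\|^2.\tag{5.4}$$
For $b=\{x,x+e_i\}$ we have $\pi_bI(\Psi)=(\eta_x-\eta_{x+e_i})g^b_{x,i}$. These two facts give the second bound in (5.3).

No bond affects both $\bar g_x$ and $\tau_xF$. Hence, by (2.1), $L\tilde I(\Psi)$ equals
$$\mathsf L:=\sum_{x,i,j}D_{ij}(\eta_x-\eta_{x+e_j})\,g_{x,i}^{\{x,x+e_j\}}$$
plus the sums over $x,i,j$ of five terms:
$$\bar g_{x,i}\,\tau_x\operatorname{div}E_i,\qquad(\bar g_{x,i}-\bar g_{x-e_j,i})\,\tau_x\operatorname{div}E'_{ij},\qquad\sum_bc_b\,\tau_xF_i\,\pi_b\bar g_{x,i},$$
$$\tau_xw_i\,\big(g_{x,i}^{\{x,x+e_i\}}-\bar g_{x,i}\big),\qquad D_{ij}(\eta_x-\eta_{x+e_j})\big(\bar g_{x,i}-g_{x,i}^{\{x,x+e_j\}}\big).$$
In the first two, the prefactor commutes with the exchanges involved. The summands of the other three are odd under the corresponding bond. So all five are divergences.

The first flux has norm at most $Ck^Cn^{-\gamma}\|\nabla\Psi\|$. This uses independence, Young's convolution inequality and $\sum_b\|E_{i,b}\|\le Cn^{-\gamma}$.

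For the others, note that changing the set integrated out near $x$ involves only $1_\Delta\nabla\Psi$. The difference $g_x-g_{x-e_j}$ involves only $\nabla^2\Psi$. The function $\pi_b\bar g_x$ involves $\nabla^2\Psi$ if $b$ avoids $B_{2n}(x)$, and $1_\Delta\nabla\Psi$ if $b$ crosses its boundary. Together with (5.4), this proves (5.2).

Finally, summation by parts gives
$$I(\mathcal A\Psi)=\frac k{\sqrt{k!}}\sum_{\mathbf x,i,j}D_{ij}\nabla_{1,i}\Psi(\mathbf x)\,(\omega_{\mathbf x}-\omega_{\mathbf x'}),\qquad\mathbf x'=(x_1+e_j,x_2,\dots,x_k),$$
and the same formula holds for $I^\sharp$. The terms where neither tuple has a repetition give $\mathsf L$. For $I$, the other terms pair up into $\omega_x\omega_{x+e_j}$ times $\nabla_{2,j}\nabla_{1,i}\Psi(x,x,\cdot)$. This gives $\mathcal C$. For $I^\sharp$, each other term is the divergence of a flux near $\mathbf x$, of size at most $C_k|1_\Delta\nabla\Psi(\mathbf x)|$. ∎

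**Locality.** In this proof, each flux, the corrector $(\tilde I-I)(\Psi)$ and the gradient $(\pi_b\tilde I(\Psi))_b$ is a sum of linear maps applied to $\nabla\Psi$, $1_\Delta\nabla\Psi$ or $\nabla^2\Psi$. These maps obey the stated bounds on arbitrary kernels. They send a kernel supported at $\mathbf x$ to an object living within distance $C(n+k)$ of the points $x_i$. The same holds for $I^\sharp-I$, which is a map of $1_\Delta\Psi$ with norm at most $C_k$. We may therefore localize all these objects by cutting the kernels *after* differentiating.

### 5.3 Reduction to bounded degree

Let $f$ be $(m,\ell)$-local with $\|f\|\le1$. Let $f'$ be its local evolution at time $\ell^2$, supported in the enlarged set $X'$. Write $f'=\sum_kI(f'_k)$, with symmetric kernels vanishing on the diagonals.

**Lemma 5.3.** *Let $n=\ell^c$, with $c>0$ sufficiently small. There is $\gamma_1=\gamma_1(c)>0$ with the following property. Let $\lambda=\varkappa\ell$, where $\varkappa\le\ell$ is a positive power of $N$. Choose $k_0$ with $\varkappa^{k_0/4}\ge\ell$. Then, for large $N$,*
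$$\Big\|e^{\lambda^2L}f'-\sum_{k\le k_0}I\big(p_{\lambda^2}^{\otimes k}f'_k\big)\Big\|\le\ell^{-\gamma_1}.$$
*The exponent $\gamma_1$ does not depend on $m$ or $\varkappa$.*

*Proof.* The spectral theorem gives $\mathcal E(f')\le C\ell^{-2}$. For $x\in X'$, let $y(x)$ be the first point outside $X'$ in direction $e_1$. Then
$$\sum_kk\|f_k'\|^2=\tfrac12\sum_{x\in X'}\|\pi_{x,y(x)}f'\|^2\le C_m\log^4N .$$
So the degrees above $k_1$ cost at most $C_mk_1^{-1/2}\log^2N$. We shall take $k_1$ a small power of $n$.

Let $k\le k_1$. We first bound the part of $f_k'$ on sets containing two adjacent sites. In such a set, select one of these sites and move it to a uniformly chosen free site within distance $\sqrt\ell$. Each resulting set arises in at most $2dk^2$ ways. By the path inequality, this part has squared norm at most $Ck^2\ell^{-d/2}+C\ell\,\mathcal E(f')$. Consequently $\|\nabla f'_k\|^2\le Ck^C\ell^{-1/2}$.

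Put $t_0=\ell^{1/4}$ and $\Psi_t=p_{t_0+t}^{\otimes k}f_k'$. Then $\|\Psi_0-f_k'\|\le Ck^C\ell^{-1/8}$ and $\int_0^\infty\|\nabla\Psi_t\|^2dt\le C$. Moreover,
$$\|\nabla^j\Psi_t\|\le Ck^C(t_0+t)^{-j/2},\qquad\|1_\Delta\nabla^j\Psi_t\|\le(kn)^C(t_0+t)^{-j/2-d/4}.$$
The last bound uses $\ell^2\to\ell^\infty$ smoothing in one variable. Apply (5.1) and Lemma 5.2 to $e^{tL}\tilde I(\Psi_0)-\tilde I(\Psi_t)$. This gives
$$\big\|e^{\lambda^2L}I(f'_k)-I(p_{\lambda^2}^{\otimes k}f_k')\big\|\le Ck^Cn^{-\gamma}+(kn)^C\ell^{-1/16}.$$
With our choices of $n$ and $k_1$, the sum over $k\le k_1$ is at most a negative power of $\ell$.

Finally, $\|p_{\lambda^2}^{\otimes k}f_k'\|\le(C\lambda^{-d}|X'|)^{k/2}\|f_k'\|\le\varkappa^{-k/4}\|f'_k\|$. This removes the degrees $k>k_0$. ∎

### 5.4 Proof of Proposition 5.1

**One generation.** Evolve $f$ locally for time $\ell^2$, and then for a further time $\lambda^2$. At times $\ell^2+t$ with $t\ge\lambda^2$, use
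$$\Psi_t=p_t^{\otimes k}f_k',\qquad V_t=I^\sharp(\Psi_t),\qquad Z_t=\tilde I(\Psi_t)-V_t .$$
Summation over $k\le k_0$ is understood. Here we cut $p_t$ off smoothly at distance $\sqrt t\log^2N$ and normalize its mass to one. This produces only negligible errors.

At $t=\lambda^2$, replace the local evolution by $V_{\lambda^2}$. Call the difference the *first child* of $f$. By Lemma 5.3 its norm is at most $C\ell^{-\gamma_1}$, after decreasing $\gamma_1$ to account for $I^\sharp-I$.

If $\iota=1$, the first child is again a local divergence. Indeed, local evolution and projection on a degree preserve divergences. Also, $V_{\lambda^2}-\sum_{k\le k_0}I(f_k')$ is a divergence, because $p_t$ has mass one.

If $\iota=1$, then $f'_k$ also sums to zero on every product of connected components of $X'$. These components have diameter at most $\lambda$. Hence, for both values of $\iota$, for $t\in[\sigma\lambda^2,(\sigma+1)\lambda^2]$ with $\sigma\ge1$,
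$$|\nabla^j\Psi_t(\mathbf x)|\le Ct^{-j/2}\sigma^{-\iota/2}\sum_{\mathbf y}|f_k'(\mathbf y)|\prod_it^{-d/2}e^{-c|x_i-y_i|/\sqrt t}.$$
Moreover $\|f_k'\|_{\ell^1}\le|X'|^{k/2}\le\lambda^{kd/2}$. Let $Q$ run over products of grid cubes of side $\lambda$. With suprema over the time interval, we obtain
$$\sum_Q\sup_t\|1_Q\nabla^j\Psi_t\|\le C\lambda^{-j}\sigma^{-(j+\iota)/2}.\tag{5.5}$$
Inserting $1_\Delta$ gains a further factor $(n/\lambda)^{d/2}\sigma^{-d/2}$.

By locality, write $J^\sharp=\sum_QJ_Q$ and $Z=\sum_QZ_Q$. On each time interval, define
$$u=\tilde I(\Psi_t)+\sum_Qy_Q,\qquad\partial_ty_Q=L_Yy_Q+\operatorname{div}J_Q-\partial_tZ_Q,\qquad y_Q(\sigma\lambda^2)=-Z_Q(\sigma\lambda^2).$$
Each $y_Q$ is a local evolution, with its own set $Y$. By Lemma 5.2, $(\partial_t-L)u$ is negligible inside the interval.

The function $u$ starts the interval at $V$ and ends it at $V+\sum_Q(y_Q+Z_Q)$. Each $y_Q+Z_Q$ is a local divergence. Remove these functions at the end of the interval, and call them children of $f$. By (5.1)–(5.3) and (5.5), their total norm is at most
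$$C(n^{-\gamma}+n^C\lambda^{-1/2})\,\sigma^{-(1+\iota)/2}\le\ell^{-\gamma_1}\sigma^{-(1+\iota)/2},\tag{5.6}$$
again after decreasing $\gamma_1$. All children are $(\max(m,k_0),\varkappa^2\ell)$-local.

The same estimates give three bounds for this single piece.

- Its norm, as a sum of local functions, is at most $C\sigma^{-\iota/2}$.
- Its difference from $I(\Psi_t)$ has norm at most $C\sigma^{-(1+\iota)/2}$.
- The sum of its bond gradients has $L^2$ norm over the interval at most $n^C(\lambda\log^2N)^{d/2}\sigma^{-(1+\iota)/2}$.

The last bound uses Cauchy–Schwarz over the bonds of each local piece. By (5.1), the first and last bounds also hold, with $\sigma=1$, during the initial local evolutions.

**Iteration.** Apply the construction to each child from its time of birth, and add the results. This cancels the jumps. In generation $j$, use the scale $\varkappa^{2j}\ell$ and the same $n$.

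All descendants are divergences, except possibly the chain of first children. Those are born within time $\varkappa^{Cj}\ell^2$. For $\sigma\le N^2$ we have
$$\sum_{1\le s\le\sigma}s^{-(1+\iota)/2}(\sigma-s+1)^{-p}\le C\sigma^{1-p-(1+\iota)/2}\log N\qquad(p=\tfrac12,1).\tag{5.7}$$
By (5.6) and (5.7) with $p=1$, the descendants of generation $j$ born in $[t,t+\ell^2]$ have total norm at most
$$\varkappa^{C_j}\ell^{-j\gamma_1}[t]^{-(1+\iota)/2}.\tag{5.8}$$
Here $C_j$ depends only on $j$ and $d$. Logarithms and multiplicative constants are absorbed in $\varkappa^{C_j}$.

Choose the parameters in the following order.

1. Take $n=\ell^c$ with $n^C\le N^{\zeta/4}$. This fixes $\gamma_1$.
2. Take $j_*$ with $\ell^{-j_*\gamma_1}\le N^{-A-4}$.
3. Take $\varkappa$ to be so small a power of $N$ that all powers of $\varkappa$ arising up to generation $j_*$ are at most $N^{\zeta/4}$. This fixes $k_0$.
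4. Leave generation $j_*$ untreated. There are polynomially many pieces, all polynomially bounded. Take $m'$ so large that their sup-norm terms in $\|\cdot\|_*$ are harmless.

Now (5.8) gives (a). The single-piece bounds, together with (5.7) and (5.8), give (b).

For (c), take $S_t=0$ if $t\le8R^2$. Otherwise, let $S_t$ be the sum of the terms $I(\Psi)$ of all pieces older than $2R^2$. Each such $\Psi$ is a combination of tensor products of heat kernels. For a divergence, we use the zero-sum property to replace one factor by a difference of two heat kernels, centred within distance $\lambda$. These factors are multiples of $R$-bumps, and (5.7) gives the stated coefficient mass.

The remaining parts of the old pieces are bounded using (5.7) with $p=1$. By (5.8), the young pieces contribute at most
$$N^{\zeta/2}[t]^{-(1+\iota)/2}\sum_{s\le2R^2/\ell^2}s^{-1/2}.$$
This proves (c). ∎

## 6. Proof of the theorem

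Write $\operatorname{sd}_t$ for standard deviation under $\mu_t$, and $\Phi^\phi=\sum_x\phi(x/N)\eta_x$. Define the finite quantity
$$\mathcal M=N^{d/2}+\sup_{t\le TN^2}\ \sup_{\|\phi\|_{C^6}\le1}\operatorname{sd}_t(\Phi^\phi).$$
Choose exponents $\kappa\gg\kappa_1\gg\delta\gg\varsigma\gg\zeta>0$, each sufficiently small in terms of the preceding ones. Put
$$r=N^{1-\delta},\qquad\beta=\delta/2,\qquad\ell=N^\varsigma .$$
In particular, fixed powers $\ell^C$ are at most $N^{\delta/2}$. Exponents written $C\delta$ have $C$ independent of $\delta$.

A *window* at time $t$ is a function $\theta$ with $|\theta|\le1$, supported in some $B_{2r}(x_0)$. Its reference density is $a=\rho_t(x_0)$. Put $\theta*f=\sum_x\theta(x)\tau_xf$.

All functions below will be supported within distance $N^{\delta/4}r$ of the origin, so they can be viewed on the torus. They will be built from cubes of side at most $\ell^4$, and used at times within $O_\delta(r^2)$ of $t$. Thus (4.6) applies to all their translates occurring in $\theta*f$.

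### 6.1 Smooth polynomials

Consider an $R$-monomial $\mathsf m$ with $R=N^{1-\upsilon}$ and $\delta\le\upsilon\le\kappa_1$. Let $\ell'\le\ell^4$ be its normalizing scale. By inclusion–exclusion, $\tau_x\mathsf m=\mathcal P(Z_x)$. Here $\mathcal P$ is a polynomial depending only on the degree $k$, and its variables are
$$Z_{S,x}=(\ell')^{|S|d}\sum_y\prod_{i\in S}\psi_i(y-x)\,\omega_y^{|S|},\qquad\emptyset\ne S\subset\{1,\dots,k\}.$$

Each $Z_{S,x}$ is affine in $\eta$. Its coefficient function is at most $\ell^C$ times an $R$-bump. Its mean $z_{S,x}$ under $\nu^t$ is $O(1)$. By (3.7),
$$|Z_x-z_x|\le N^{-\kappa/3}$$
outside an event of negligible $\mu_t$-probability. Trigonometric interpolation of the bump gives $\operatorname{sd}_t(Z_{S,x})\le N^{-d+C\upsilon}\mathcal M$.

On the good event, $\mathcal P$ is $O(1)$-Lipschitz. Its first-order Taylor remainder at $z_x$ is $O(N^{-\kappa/3})$-Lipschitz there. Everywhere, both are polynomially bounded. Therefore
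$$\operatorname{sd}_t(\theta*\mathsf m)\le N^{C\upsilon}\mathcal M,\qquad\operatorname{sd}_t\Big(\theta*\mathsf m-\sum_y\phi'(y)\eta_y\Big)\le N^{C\upsilon-\kappa/3}\mathcal M,\tag{6.1}$$
where $\sum\phi'\eta$ is the linear part of $\sum_x\theta(x)\nabla\mathcal P(z_x)\cdot Z_x$.

If $|\nabla\theta|\le C/r$, then $|\nabla\phi'|\le N^{-1+C\delta}$. Indeed, $\phi'$ is a sum of convolutions of the coefficient functions with $x\mapsto\theta(x)\partial_S\mathcal P(z_x)$, and $|\nabla_xz_x|\le\ell^C/N$.

### 6.2 General observables

**Lemma 6.1.** *For fixed $m$, any window $\theta$, and $f$ supported within distance $N^{\delta/8}r$ of the origin,*
$$\operatorname{sd}_t(\theta*f)\le N^{C\delta}\mathcal M\,\|f\|_{m,\ell^2}.$$

*Proof.* By linearity, take $f$ local and of norm one. Let $u$ be given by Proposition 5.1 with $A=d+1$, and let $s=(t-r^2)_+$. Dynkin's formula, part (a) and (4.6) give
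$$(\theta*f)(\eta(t))=(\theta*u_{t-s})(\eta(s))+M+O_{L^2}(1),$$
where $M$ is a martingale increment. By (4.6), Young's convolution inequality and part (b),
$$\mathbb EM^2\le N^\zeta\|\theta\|_{\ell^2}^2\int\mathsf g^2\le N^{d+\delta}.$$

Suppose $s=0$. Under $\mu_0$, a translate of a local piece is independent of all but $\ell^C$ other translates. So part (b) gives $\operatorname{sd}_0(\theta*u_t)\le N^{d/2+\delta}$.

Suppose $s>0$. Use part (c) with $R=N^{1-2\delta}$, together with (6.1). This gives
$$\operatorname{sd}_t(\theta*f)\le N^{C\delta}\mathcal M+\operatorname{sd}_s(\theta*f_1),\qquad\|f_1\|_*\le N^{-\delta/2}.$$
Repeat the argument for $f_1$, with the same $\theta$ and $a$. After $\lceil4d/\delta\rceil$ repetitions, the remaining term is $O(1)$ by (4.6). The number of cubes stays bounded in $N$. Their side stays below $\ell^3$, because $\zeta$ is small. ∎

### 6.3 One mesoscopic time step

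Take $F,G,E$ from the unfrozen version of Lemma 2.1 with $n=\ell$. Put
$$v^\phi=\Phi^\phi+\sum_x\nabla\phi(x)\cdot\tau_xF,$$
where $\nabla\phi$ is the lattice gradient of $\phi(\cdot/N)$.

**Lemma 6.2.** *Let $\|\phi\|_{C^4}\le1$, $0\le t-s\le r^2$ and $\psi=U_{s/N^2,t/N^2}\phi$. Then*
$$\Phi^\phi(\eta(t))=\Phi^\psi(\eta(s))+M^\phi+M'+\mathrm{err}.$$
*Here $M^\phi$ is the increment over $[s,t]$ of the Dynkin martingale of $v^\phi$, and $M'$ is another martingale increment. With $\kappa_2=\kappa_1/(2d+14)$,*
$$\mathbb E(M')^2\le\ell^{-\gamma}(t-s)N^{d-2},\qquad\operatorname{sd}(\mathrm{err})\le N^{-\kappa_2+C\delta}\mathcal M .$$

*Proof.* By (2.1),
$$Lv^\phi=\sum_x\nabla\phi\cdot\tau_x\operatorname{div}E+\sum_x\nabla^-\nabla\phi:\tau_xG .$$
Use a smooth partition of unity at scale $r$. It writes this as a sum of $O(N^{d\delta})$ terms $N^{-1}\theta*\operatorname{div}E_i$ and $N^{-2}\theta*G_{ij}$, with windows satisfying $|\nabla\theta|\le C/r$.

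*Construction.* In each window, let $u^G$ be the approximate evolution of $G_{ij}$ from Proposition 5.1. For $u^E$, first evolve $\operatorname{div}E_i$ locally for time $\ell^2$, and then apply Proposition 5.1 with $\iota=1$. Since $\|E_i\|\le\ell^{-d/2-\gamma}$, the spectral theorem gives
$$\|u^E_{\ell^2}\|\le C\ell^{-1-d/2-\gamma},\qquad\mathcal E\Big(\int_0^{t'}u^E\Big)\le C\ell^{-d-2\gamma}\quad(t'\le\ell^2).$$
Together with part (b), this yields, for $t'\le r^2$,
$$\sum_b\Big\|\pi_b\int_0^{t'}u^E\Big\|_*\le N^{C\zeta}\ell^{-\gamma},\qquad\sum_b\Big\|\pi_b\int_0^{t'}u^G\Big\|_*\le\ell^Cr.\tag{6.2}$$

Let $W_{t'}$ be the sum of all the terms $N^{-1}\theta*\int_0^{t'}u^E$ and $N^{-2}\theta*\int_0^{t'}u^G$. By part (a), $(\partial_{t'}-L)(v^\phi+W_{t'})$ is as small a power of $N$ as we wish. Hence
$$v^\phi(\eta(t))=(v^\phi+W_{t-s})(\eta(s))+M^\phi+M'+O_{L^2}(1),\tag{6.3}$$
where $M'$ is the martingale of $W$.

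Each bond is affected by at most $N^{C\zeta}$ windows. By (6.2) and (4.6), $\pi_bW$ has $L^2$ norm at most $N^{-1+C\zeta}(\ell^{-\gamma}+\ell^CN^{-\delta})$ under the true law. This proves the bound on $M'$.

*Linearization.* Apply part (c) with $R=N^{1-\kappa_1}$ and integrate in time. We obtain $W_{t-s}=\mathcal S+\mathcal R$. The term $\mathcal S$ is a combination of functions $\theta*\mathsf m$, with total coefficient mass at most $N^{C\delta}$. The term $\mathcal R$ is a sum of functions $\theta*f$, with
$$\sum\|f\|_*\le N^{C\delta}\big(R/N+Rr/N^2\big)\le N^{-\kappa_1+C\delta}.$$
Lemma 6.1 controls $\mathcal R$ and $v^\phi-\Phi^\phi$, and (6.1) controls $\mathcal S$. Therefore
$$\Phi^\phi(\eta(t))=\sum_x\big(\phi(x/N)+\phi'(x)\big)\eta_x(s)+M^\phi+M'+\mathrm{err}',\tag{6.4}$$
where $\operatorname{sd}(\mathrm{err}')\le N^{-\kappa_1+C\delta}\mathcal M$. The function $\phi'$ is deterministic, and $|\nabla\phi'|\le N^{-1+C\delta}$.

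*Identification of $\phi'$.* Let $\|\xi\|_{C^6}\le1$ and $0\le\epsilon\le N^{-\kappa_1/2}$. Start a new process at time $s$ from the product measure with profile $\rho_s+\epsilon\xi$. Let $\rho^\epsilon$ be its hydrodynamic solution. Lemma 3.2 and Proposition 4.1 apply to it uniformly. So (6.3) holds for this process with the same function $W$.

Take expectations in (6.3). Use (3.7) on the left, (4.6) for $\mathcal R$, and Taylor's formula for $\mathcal S$. Subtracting the case $\epsilon=0$ gives
$$\int\phi\,(\rho^\epsilon_t-\rho_t)=\epsilon N^{-d}\sum_x(\phi+\phi')\xi+O(N^{-\kappa_1+C\delta}).$$
The linearization of the hydrodynamic equation is dual to $U$. So the left side is $\epsilon\int\psi\xi+O(\epsilon^2)$. Taking $\epsilon=N^{-\kappa_1/2}$, we get
$$\Big|N^{-d}\sum_x(\phi+\phi'-\psi)\xi\Big|\le N^{-\kappa_1/2+C\delta}\|\xi\|_{C^6}.$$

The function $\phi+\phi'-\psi$ has macroscopic Lipschitz constant at most $N^{C\delta}$. Testing against a mollifier of width $N^{-\kappa_2}$ gives
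$$\|\phi+\phi'-\psi\|_\infty\le N^{-\kappa_2+C\delta}.$$
By Lemma 6.1 with $f=\eta_0$, we may replace $\phi+\phi'$ by $\psi$ in (6.4), with the stated error. ∎

### 6.4 Conclusion

Let $\|\phi\|_{C^6}\le1$. By parabolic regularity, the functions $U_{s,t}\phi$ are bounded in $C^4$. Divide $[0,t]$ into $O(N^{2\delta})$ intervals $[t_{j-1},t_j]$ of length at most $r^2$. Put $\phi_j=U_{t_j/N^2,t/N^2}\phi$. Summing Lemma 6.2 gives
$$\Phi^\phi(\eta(t))=\Phi^{\phi_0}(\eta(0))+\sum_jM^{\phi_j}+\sum_jM'_j+\mathrm{Err}.\tag{6.5}$$
Since $\delta\ll\kappa_1$, we have $\operatorname{sd}(\mathrm{Err})\le N^{-\kappa_2/2}\mathcal M$. By orthogonality, $\mathbb E(\sum_jM_j')^2\le C\ell^{-\gamma}N^d$.

On the $j$-th interval, the predictable bracket of $M^{\phi_j}$ grows at rate
$$N^{-2}\sum_x\partial\phi_j\cdot(\tau_x\Gamma_F)\,\partial\phi_j+O(\ell^CN^{d-3}).$$
The function $\Gamma_F$ has range $C\ell$ and is bounded by $\ell^C$. Apply Lemma 3.2, the entropy and Hoeffding inequalities, and (2.2). Uniformly in time, this rate equals
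$$N^{d-2}\Big(\int2\chi(\rho)\,\partial\phi_j\cdot D(\rho)\partial\phi_j+O_{L^1}(\ell^{-\gamma})\Big).\tag{6.6}$$

The initial term in (6.5) has variance $O(N^d)$, and so do the martingales. Taking the supremum over $t$ and $\phi$,
$$\mathcal M\le CN^{d/2}+N^{-\kappa_2/2}\mathcal M .$$
Hence $\mathcal M\le CN^{d/2}$. This is part 1 of the theorem.

Centre (6.5) and divide by $N^{d/2}$. In macroscopic time this gives
$$Y^N_t(\phi)=Y_0^N(U_{0,t}\phi)+N^{-d/2}\sum_jM^{\phi_j}+O_{L^2}(N^{-c}).\tag{6.7}$$
The first term satisfies the central limit theorem for independent variables. The martingale has jumps at most $\ell^CN^{-1-d/2}$. By (6.6), its bracket converges in $L^1$ to
$$\int_0^t\!\int2\chi(\rho)\,\nabla U_{u,t}\phi\cdot D(\rho)\nabla U_{u,t}\phi\;du .$$
The martingale central limit theorem gives a Gaussian limit, independent of the initial field.

The same argument applies to any linear combination $\sum_iY^N_{s_i}(\psi_i)$, using a partition that contains the times $s_i$. The $L^2$ error in (6.7) and the $L^1$ convergence of the brackets also give convergence of the covariances.

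Finally, summing Lemma 6.2 from $s$ to $t$ gives
$$\|Y^N_t(\phi)-Y_s^N(U_{s,t}\phi)\|_{L^2}\le C\big(\sqrt{t-s}+N^{-c}\big)\|\phi\|_{C^6}.$$
So each Fourier mode is asymptotically equicontinuous in mean square. For $k>6+d/2$, part 1 makes the high modes uniformly small in $H^{-k}$. Thus $Y^N$ is approximated in $L^2([0,T];H^{-k})$ by finitely many modes at finitely many times, and convergence in law in that space follows. ∎
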